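\documentclass[reqno]{amsart}
\usepackage{geometry,amssymb,mathtools}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\E{\mathbb E}\def\eps{\varepsilon}
\def\cR{\mathcal R}\def\cL{\mathcal L}\def\cK{\mathcal K}
\def\cN{\mathcal N}\def\cB{\mathcal B}\def\cP{\mathcal P}
\def\sA{\mathsf A}\def\sm{\mathsf m}\def\ev{\mathrm{ev}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Two-dimensional nematics with unequal Frank constants]{Absence of
long-range order in two-dimensional nematics with unequal Frank constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a two-dimensional nematic described by the Frank energy, with an
isotropic short-distance regularization and without disclinations. When the
splay and bend constants differ, the director cannot be rotated without also
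rotating the plane, and the Mermin--Wagner theorem does not apply. We prove that
there is nevertheless no long-range order at any low temperature, provided the
ratio of the two constants lies in a fixed neighborhood of one. We also show
that director correlations decay as an exact power law and that the director
angle converges to an isotropic Gaussian free field. The main tool is a
renormalization map whose expanding directions are controlled by exact
consequences of rotational symmetry. For this range of constants, the result
settles a question going back to Straley and confirms a prediction of Nelson and
Pelcovits.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns orientational order in two-dimensional liquid crystals. A
nematic film is described by a director $\mathbf n=(\cos\theta,\sin\theta)$. With
splay constant $1-\delta$ and bend constant $1+\delta$, its Frank energy is
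\begin{equation}\label{eq:frank}
\frac12\int(1-\delta)(\operatorname{div}\mathbf n)^2
+(1+\delta)(\operatorname{curl}\mathbf n)^2
=\frac12\int|\nabla\theta|^2+\int W(R_{-\theta}\nabla\theta),
\end{equation}
where $R_\alpha$ is the rotation by $\alpha$ and
$W(\xi)=\frac\delta2(\xi_1^2-\xi_2^2)$. We allow any potential $W$ satisfying
\begin{equation}\label{eq:W}
W\in C^4(\R^2),\quad W(-\xi)=W(\xi),\quad W(0)=0,\quad
\eps:=\sup\|D^2W\|+\sup\|D^4W\|<1.
\end{equation}
To obtain a probability measure one needs a short-distance regularization. It
must not single out a direction, which rules out a lattice. We fix a polynomial
$P(y)=\prod_{i=1}^q(1+s_iy)$, with $q\ge6$ and distinct $s_i>0$, and use the local
Hamiltonian
\[
\mathcal H(\theta):=\frac12\int\nabla\theta\cdot P(-\Delta)\nabla\theta
+\int W(R_{-\theta}\nabla\theta).
\]
Its Gibbs measure at temperature $T$ on the torus $\R^2/\ell\Z^2$ is defined by
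\begin{equation}\label{eq:model}
\av F_\ell:=\frac{\E\big[F(\theta)\exp(-T^{-1}\int W(R_{-\theta}\nabla\theta))\big]}
{\E\big[\exp(-T^{-1}\int W(R_{-\theta}\nabla\theta))\big]}.
\end{equation}
Under $\E$, the non-zero modes of the real field $\theta$ are centered Gaussian
with spectral density $T/(|k|^2P(|k|^2))$, and its spatial average is independent
of them and uniform on $[0,2\pi)$.

In the plane, $\mathcal H$ is invariant under translations and under the rotations
\begin{equation}\label{eq:sym}
\theta\mapsto\theta^\alpha,\qquad\theta^\alpha(x):=\theta(R_{-\alpha}x)+\alpha .
\end{equation}
Can this symmetry be broken at low temperature? When $\delta=0$ the director can
also be rotated on its own. Such interactions are called separable, and for them
arguments of Mermin--Wagner type exclude order; see Straley \cite{Straley} and
Angelescu, Romano and Zagrebnov \cite{ARZ}. Straley pointed out in 1971 that the
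Bogoliubov inequality does not settle the non-separable case, which is the
generic one for liquid crystals. The symmetry \eqref{eq:sym} is by itself no
obstacle to order, since two-dimensional crystals are expected to break it
\cite{Mermin,Halperin}. For nematics, Nelson and Pelcovits \cite{NP} predicted by
a momentum-shell calculation that fluctuations drive the two Frank constants to a
common value, so that correlations decay as a power law; see also \cite{Deem}.
Simulations of hard needles agree with this picture \cite{FE,Vink}. We know of no
earlier proof that \eqref{eq:frank} has no order at low temperature, for any
$\delta\ne0$.

A \emph{local observable} is a smooth function of finitely many values
$\theta(x_1),\dots,\theta(x_n)$ which is $2\pi$-periodic in each of them. We write
$\tau_xF$ for the translate of $F$ by $x$, and $F^\alpha(\theta):=F(\theta^\alpha)$.

\begin{thm}\label{thm:main}
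There are $\eps_0,C_0>0$ and an integer $L$, depending only on $P$, with the
following property. Let $W$ satisfy \eqref{eq:W} with $\eps\le\eps_0$, and let
$0<T\le1$. Then there are $\gamma>0$ and $\kappa>0$, with $|\kappa-1|\le C_0\eps$,
such that:
\begin{enumerate}
\item The limit $\av F:=\lim_{N\to\infty}\av F_{L^N}$ exists for every local
observable. It satisfies $\av{F^\alpha}=\av{\tau_xF}=\av F$ and
\[
|\av{F\,\tau_xF'}-\av F\av{F'}|\le C(F,F',T)(1+|x|)^{-\gamma}.
\]
\item For every integer $p\ge1$ with $p^2T\le4$ there is $c_p>0$ such that
\[
\av{e^{ip(\theta(0)-\theta(x))}}=(c_p+o(1))\,|x|^{-p^2T/(2\pi\kappa)},
\qquad|x|\to\infty.
\]
\item For every smooth real $f$ with mean zero on $\R^2/\Z^2$,
\[
\lim_{N\to\infty}\Big\langle\exp\int\theta(L^Nx)f(x)\,dx\Big\rangle_{L^N}
=\exp\Big(\frac T{2\kappa}\int f\,(-\Delta)^{-1}f\Big).
\]
\end{enumerate}
\end{thm}

The case $p=2$ of part (2) concerns the nematic order parameter. We stress that
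$\eps_0$ does not depend on $T$, so the theorem applies to one fixed Hamiltonian
at all low temperatures. The range $T\le1$ contains the whole range
$T\le\pi\kappa/8$ in which disclinations are expected to be bound. The theorem
does not cover large anisotropy, disclinations or hard needles; see
Section~\ref{sec:open}.

The Mermin--Wagner theorem \cite{MW} has been extended to very general
interactions, including singular and hard-core ones
\cite{MS,Pfister,ISV,Richthammer}. These results treat internal symmetries and
translations, whose generators do not grow with the distance from the origin. Our
proof uses instead the renormalization group for polymer activities, developed by
Brydges and Yau \cite{BY}, Dimock and Hurd \cite{DH} and Brydges \cite{Brydges}.
The works closest to ours treat periodic perturbations of the planar free field
\cite{DH,Falco,BPR}, in the regime where no periodic term grows under
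renormalization. Here the number of growing terms tends to infinity as $T\to0$.
The finite-range decomposition below follows Bauerschmidt \cite{Bauerschmidt}, and
the assignment of small polymers to single blocks is adapted from \cite{ABKM}.
Controlling running couplings through an exactly solvable reference model and Ward
identities is an idea from the theory of one-dimensional fermions \cite{BGPS,BM}.
We prove all the renormalization estimates that we use.

\subsection{Overview of the proof}

\subsubsection{The argument for separable potentials}
Suppose that $W$ is radial. Let $u$ equal $\alpha$ on the disk of radius $R$,
vanish outside the disk of radius $R^2$, and interpolate smoothly and
logarithmically. The first-order terms cancel in
\[
\mathcal H(\theta+u)+\mathcal H(\theta-u)-2\mathcal H(\theta)\le C\alpha^2/\log R,
\]
and the Cauchy--Schwarz inequality then shows that the director in the disk has no
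preferred direction \cite{Pfister}. If $W$ is not radial, the left-hand side grows
with the area of the disk. Rotating the disk along with the director does not
help, as it shears the field outside.

\subsubsection{The argument for general potentials}
We integrate out the field one scale at a time, using isotropic covariances. The
effective interaction contracts except in two families of directions: potentials
$\int f(\theta)$, which expand, and elastic terms
$\int\nabla\theta\cdot\sA(\theta)\nabla\theta$, which are marginal. Both $f$ and
$\sA$ can be read off from the response of the system to a nearly constant
background field. Although our expansion uses square blocks, this response is
exactly covariant under \eqref{eq:sym}. Hence $f$ is constant and
$\sA(\theta)=R_\theta AR_{-\theta}$ for a single matrix $A$.

The traceless part $A^\circ$ of $A$ shrinks by a relative amount of order $T$ per
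scale. A direct estimate of the nonlinear terms gives errors of order
$\eps|A^\circ|$, which is too large when $T\ll\eps$. We therefore compare the
system with the Gaussian model having the constant matrix $A$, for which $A$ does
not move at all. The difference is of order $\sqrt T|A^\circ|$. As in the
separable case, its leading term cancels when a fluctuation is paired with its
negative, and only the even part, of order $T|A^\circ|$, affects $A$. This reduces
the errors to order $\eps T|A^\circ|$.

\subsubsection{Reader's guide}
Section~\ref{sec:map} lists the properties of the renormalization map, defines the
map and verifies the properties. Section~\ref{sec:ward} derives the consequences
of rotational symmetry. Section~\ref{sec:flow} shows that the effective
interaction tends to zero, and Section~\ref{sec:proof} deduces
Theorem~\ref{thm:main}. Open questions are collected in Section~\ref{sec:open}.

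Constants $C,c$ depend only on $P$. The odd integer $L$ is large in terms of them,
and constants $C_L$ may also depend on $L$. None of these depend on $T$ or on the
scale.

\section{The renormalization map and its properties}\label{sec:map}

\subsection{Decomposition of the Gaussian field}
Put $g:=\sqrt T\le1$ and $\theta=g\phi$. Fix $0<\sigma_0\le1/25$ so that
$P+\sigma$ has $q$ distinct negative roots whenever $|\sigma|\le\sigma_0$. For
such $\sigma$ let $\E_\sigma$ be the law under which $\phi$ has spectral density
\[
\hat C(k):=\frac1{|k|^2(P(|k|^2)+\sigma)}
\]
and a uniform spatial average in $[0,2\pi/g)$. Then
$\av F_\ell=\E_\sigma[Fe^U]/\E_\sigma[e^U]$, where
\[
U(D,\phi):=\int_D\frac\sigma2|\nabla\phi|^2-g^{-2}W(gR_{-g\phi}\nabla\phi)
\]
and $U$ alone denotes the integral over the torus. The value of $\sigma$ is chosen
in Section~\ref{sec:flow}. All estimates are uniform in it.

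\begin{lem}\label{lem:cov}
There are radial covariances $\Gamma_j$, $j\ge0$, supported in $\{|x|\le1/4\}$,
with $\hat\Gamma_j(k)$ continuous in $\sigma$, such that
\begin{gather}
c(1+|k|^2)^{-2q-1}\le\hat\Gamma_j(k)\le C(1+|k|^2)^{-1}(1+|k|^2/L^2)^{-q},
\label{eq:cov1}\\
0\le\hat C(k)-\sum_{i<j}L^{2i+2}\hat\Gamma_i(L^{i+1}k)
\le C|k|^{-2}(1+L^{2j}|k|^2)^{-q},\label{eq:cov2}\\
\Big|\sum_{i<j}\Gamma_i(0)-\frac{j\log L}{2\pi(1+\sigma)}\Big|\le C.
\label{eq:cov3}
\end{gather}
\end{lem}

\begin{proof}
Let $-m_1,\dots,-m_q$ be the roots of $P+\sigma$. Let $\nu$ be the law of
$\sum_{i\ge1}t_im_i$, with $(t_0,\dots,t_q)$ uniform on the simplex. Then
$\nu([0,m])\asymp\min(m,1)^q$, and Feynman's formula shows that $\hat C(k)$ is a
constant multiple of $\int(|k|^2+m)^{-q-1}\nu(dm)$. The function
\[
\Upsilon(y):=\big((z-\sin z)/z^3\big)^{2q+1},\qquad z=y/(2q+1),
\]
is even, entire of exponential type $1$, and comparable to $(1+y^2)^{-2q-1}$ on
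$\R$. For a suitable constant $c'$ we thus have
$\hat C=\int_0^\infty\hat C_t\,dt/t$, where
\[
\hat C_t(k):=c't^{2q+2}\int\Upsilon\big(t\sqrt{|k|^2+m}\big)\,\nu(dm).
\]
The kernel $C_t$ is supported in $\{|x|\le t\}$, by the Paley--Wiener theorem and
the unit propagation speed of $\cos(s\sqrt{-\Delta+m})$. The estimate on $\nu$
gives $\hat C_t(k)\le Ct^2(1+t^2|k|^2)^{-q-1}$ for all $t$, and
$\hat C_t(k)\ge ct^2(1+t^2|k|^2)^{-2q-1}$ for $t\ge1$.

Let $\Gamma_j(x)$ be the integral of $C_t(L^{j+1}x)\,dt/t$ over
$[L^j/4,L^{j+1}/4]$, with the lower limit replaced by $0$ when $j=0$. Integrating
the two bounds gives \eqref{eq:cov1} and \eqref{eq:cov2}; for $j=0$ use also
$\hat\Gamma_0(k)\le L^{-2}\hat C(k/L)$. The upper bound further shows that
$\sum_{i<j}\Gamma_i(0)$ differs from $(2\pi)^{-2}\int_{|k|>L^{-j}}\hat C$ by at
most $C$. This gives \eqref{eq:cov3}.
\end{proof}

Let $\zeta_j$ be independent centered Gaussian fields with covariances $\Gamma_j$,
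periodized when we work on a torus. Write $S\phi(y):=\phi(y/L)$ and
$\xi_j:=\sum_{i<j}S^{i+1}\zeta_i$. On the torus of side $L^N$ we have, in law and
modulo the constant $2\pi/g$,
\begin{equation}\label{eq:split}
\phi=S^{N-1}\psi_N+\xi_{N-1}.
\end{equation}
Here $\psi_N$ is an independent field on the torus of side $L$. Its average is
uniform, and its non-zero modes are Gaussian with spectral density at most
$C|k|^{-2}(1+|k|^2)^{-q}$.

\subsection{Properties of the renormalization map}\label{sec:props}
A \emph{domain} $\Lambda$ is either the plane or its quotient by a rank-two
sublattice of $\Z^2$ of girth at least $L$. The girth is the least sup-norm of a
non-zero lattice vector. We will need tori which are not aligned with the axes.

A \emph{block} is a closed unit square with integer center. A \emph{polymer} $X$
is a non-empty connected union of finitely many blocks. We write $|X|$ for their
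number and $X^+$ for the open $\frac13$-neighborhood of $X$ in the sup-norm.
Disjoint polymers have disjoint neighborhoods.

Fields belong to $H^5_{\rm loc}\subset C^3$. For a $C^3$ functional $F$ put
\[
\|F\|_\phi:=\sum_{n=0}^3\frac1{n!}\sup|D^nF(\phi)[f_1,\dots,f_n]|,
\]
where the supremum is over fields $f_i$ whose derivatives of orders $0$ to $3$ are
bounded by $1$. This seminorm is submultiplicative.

An \emph{activity} $K$ assigns to every polymer $X$ of every domain a real $C^3$
functional $K(X,\phi)$, depending only on $\phi|_{X^+}$. We require invariance
under integer translations and under $x\mapsto-x$. We also require consistency: a
planar polymer whose diameter is at most half the girth of a torus has the same
activity as its projection. On a torus, let
\[
Z[K](\phi):=\sum_{\{X_i\}}\prod_iK(X_i,\phi),
\]
summed over all collections of pairwise disjoint polymers, including the empty one.

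Define
\[
|\phi|_D^2:=\sum_{1\le|\beta|\le5}\int_D|\partial^\beta\phi|^2,\qquad
G(X,\phi):=e^{\lambda|\phi|^2_{X^+}},\qquad w(X,\phi):=1+\sup_{X^+}|\phi|,
\]
and, for $r\in\{0,1,2\}$,
\[
\|K\|_r:=\sup_{X,\phi}\frac{M^{|X|-1}\|K(X)\|_\phi}{G(X,\phi)\,w(X,\phi)^r}.
\]
The small constant $\lambda$ is chosen before $L$, and the large constant $M$
after $L$. All our activities have $\|K\|_0<\infty$. For a function $u$ on $\R$
let $|u|_r:=\sup_a|u(a)|(1+|a|)^{-r}$. Matrices carry the Frobenius norm.

We identify $a\in\R$ with a constant field. The \emph{linear response} of an
activity $H$ is the pair of functions
$\dot\Phi H:=(\dot f_H-\dot f_H(0),\dot\sA_H)$, where $\dot\sA_H(a)$ is a symmetric
matrix and
\begin{equation}\label{eq:linresp}
\begin{aligned}
\dot f_H(a)&:=\sideset{}{^*}\sum_XH(X,a),\\
k\cdot\dot\sA_H(a)k&:=\sideset{}{^*}\sum_X
\big(D^2H(X,a)[k\cdot x,k\cdot x]-D^2H(X,a)[(k\cdot x)^2,1]\big).
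\end{aligned}
\end{equation}
The starred sums run over planar polymers modulo translations, and the summands do
not depend on the representative. There are at most $C^n$ classes with $|X|=n$, so
\begin{equation}\label{eq:linbound}
|\dot\Phi H|_r\le C\|H\|_r .
\end{equation}

For each $j$ we construct a map $\cR=\cR_j$, defined on a ball
$\|K\|_0\le\eps_L$, with $\cR0=0$ and linear part $\cL=\cL_j$. Writing
$\zeta=\zeta_j$, it has the following properties.
\begin{enumerate}
\item\label{p:id} There is a number $\mathcal E(K)$, linear in $K$, such that for
every torus $\Lambda$ and every field $\phi$ on it,
\[
\E\,Z[K](S(\phi+\zeta))=e^{\mathcal E(K)|\Lambda|}Z[\cR K](\phi).
\]
\item\label{p:sym} The map $\cR$ commutes with the substitution
$\phi\mapsto-\phi$. It preserves \emph{periodicity}, that is, invariance under
$\phi\mapsto\phi+2\pi/g$.
\item\label{p:smooth} For $r+r'\le2$,
\[
\|D\cR(K)H\|_r\le C_L\|H\|_r,\qquad
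\|D^2\cR(K)[H,H']\|_{r+r'}\le C_L\|H\|_r\|H'\|_{r'}.
\]
\item\label{p:contr} The linear part contracts, up to the linear response:
\[
\|\cL H\|_r\le L^{-5/6}\|H\|_r+L^{1/6}|\dot\Phi\cL H|_r,\qquad
|\dot\sA_{\cL H}(0)|\le C\log L\,\|H\|_r .
\]
\end{enumerate}

\subsection{Description of the renormalization map}
Call a polymer \emph{small} if $|X|\le16$ and \emph{large} otherwise. For a
polymer $X$ of the dilated domain $L\Lambda$, let $\bar X$ be the smallest polymer
of $\Lambda$ containing $X/L$. A walk around a spanning tree visits all blocks of
$X$ in fewer than $2|X|$ steps, and any $L$ consecutive blocks of the walk lie in
at most four blocks of side $L$. Hence
\begin{equation}\label{eq:geom}
|\bar X|\le4+|X|/4,\qquad\text{and }|\bar X|\le|X|/2\text{ if $X$ is large.}
\end{equation}
We assign $X$ to polymers $Y$ of $\Lambda$ with weights $\pi(X,Y)$ summing to one.
A large $X$ is assigned to $\bar X$. A small $X$ is assigned to each block $B$
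with weight equal to the fraction of its blocks lying in $LB$. In both cases
$X^+/L$ lies within distance $\frac1{10}$ of $Y$.

For a field $\psi=\psi(y)$ in the plane, let
\begin{equation}\label{eq:Psi}
\Psi(\psi):=\sum_{X\ni0\text{ small}}|X|^{-1}\,\E K(X,\psi+S\zeta),
\end{equation}
and define
\[
\mathsf v(a):=\Psi(a),\qquad\mathsf b_{il}(a):=D^2\Psi(a)[y_i,y_l],\qquad
\mathsf c_{il}(a):=\tfrac12D\Psi(a)[y_iy_l].
\]
Let $h(\xi):=\xi\,h_0(|\xi|/L)$, where $h_0$ is smooth, compactly supported and
equal to $1$ on $[0,1]$. With $\mathbf n_B$ the outer normal of $B$, put
\[
\mathcal E(K):=L^2\mathsf v(0),\qquad
J(B,\phi):=\mathcal E(K)+\oint_{\partial B}\mathbf n_B\cdot\mathsf c(\phi)h(\nabla\phi).
\]
The renormalization map is
\begin{equation}\label{eq:R}
\cR K(Y,\phi):=\sum\ \E\Big[\prod_i\pi(X_i,Y_i)K(X_i,S(\phi+\zeta))\Big]
\prod_l\big(e^{-J(B_l,\phi)}-1\big).
\end{equation}
The sum is over collections $\{X_i\}$ of disjoint polymers of $L\Lambda$,
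assignments $Y_i$, and sets of blocks $\{B_l\}$, such that the union of all $Y_i$
and $B_l$ is $Y$.

On a torus the boundary integrals cancel, so $\sum_BJ(B)=\mathcal E(K)|\Lambda|$.
To obtain property \eqref{p:id}, multiply $\E Z[K](S(\phi+\zeta))$ by
$\prod_B(1+(e^{-J(B)}-1))$, expand, and group the terms by the union of the $Y_i$
and $B_l$. Sets $X_i^+/L$ belonging to different components of this union are at
distance at least $4/5$. The corresponding polymers are therefore automatically
disjoint, and they see independent parts of $\zeta$. So the sum factorizes over
the components.

Since $L$ is odd and $h$ is odd, \eqref{eq:R} preserves the symmetries of an
activity and has property \eqref{p:sym}. It preserves consistency because every
polymer in \eqref{eq:R} is either small or contained in $LY$.

\subsection{Gaussian estimates and smoothness}

\begin{lem}\label{lem:reg}
If $\lambda$ is small enough, independently of $L$, the following holds. Let
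$X_i$ be disjoint polymers of $L\Lambda$ and $D=\bigcup X_i^+$. If $D/L$ lies
within distance $\frac1{10}$ of a polymer $Y$, then for $0<s\le4\lambda$,
\[
\E\exp\big(s|S(\phi+\zeta)|_D^2\big)\le2^{\sum|X_i|}\exp\big(s|\phi|^2_{Y^+}\big).
\]
\end{lem}

\begin{proof}
Put $\mathsf q(f):=|Sf|_D^2=\sum_{1\le|\beta|\le5}L^{2-2|\beta|}
\int_{D/L}|\partial^\beta f|^2$. Let $\|\cdot\|_*$ be the Cameron--Martin norm of
$\zeta$. By \eqref{eq:cov1} and $q\ge6$,
\[
\|f\|_{L^2}^2+\|\nabla f\|_{L^2}^2+\mathsf q(f)\le C\|f\|_*^2,\qquad
\E\,\mathsf q(\zeta)\le C\sum|X_i| .
\]
Thus $\mathsf q$ defines an operator on the Cameron--Martin space with norm at most
$C$ and trace at most $C\sum|X_i|$. Completing the square, the expectation equals
\[
\det(1-2s\mathsf q)^{-1/2}\,
\exp\sup_f\big(s\,\mathsf q(\phi+f)-\tfrac12\|f\|_*^2\big).
\]
The determinant factor is at most $2^{\sum|X_i|}$ for small $\lambda$.

Choose $\rho_0$ with values in $[0,1]$ and Lipschitz constant $C$, equal to $0$
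within distance $\frac1{10}$ of $Y$ and to $1$ outside $Y^+$. Then
$\rho:=1-\rho_0^2$ satisfies $|\nabla\rho|^2\le C(1-\rho)$. Let $I$ be the part of
$|\phi|^2_{Y^+}$ with $|\beta|\ge2$. Integrating the cross term by parts,
\[
\mathsf q(\phi+f)\le\int\rho|\nabla\phi|^2
+2\|f\|_{L^2}\|\operatorname{div}(\rho\nabla\phi)\|_{L^2}+2L^{-2}I+C\|f\|_*^2 .
\]
For small $\lambda$ the supremum is therefore at most
\[
s\int\rho|\nabla\phi|^2+Cs^2\Big(\int_{Y^+}(1-\rho)|\nabla\phi|^2+I\Big)+2sL^{-2}I
\le s|\phi|^2_{Y^+}.\qedhere
\]
\end{proof}

The next lemma uses a Gaussian shift to gain derivatives in the constant
direction. Let $\square:=[-16,16]^2$.

\begin{lem}\label{lem:shift}
For every $n\ge0$, the functional $\Psi^{(n)}(\psi):=\partial_a^n\Psi(\psi+a)|_{a=0}$
satisfies
\[
\|\Psi^{(n)}\|_\psi\le C(n)(\log L)^{r/2}\,\|K\|_r\,
\big(1+\sup_\square|\psi|\big)^re^{2\lambda|\psi|^2_\square}.
\]
\end{lem}

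\begin{proof}
Fix a smooth compactly supported $f_0$ equal to $1$ on $[-1,1]^2$. The lower bound
in \eqref{eq:cov1} gives $\|f_0\|_*\le C$. Adding $a$ to $\psi$ in \eqref{eq:Psi}
is the same as adding $af_0$ to $\zeta$. By the Cameron--Martin formula, this
inserts the factor $\exp(aZ-a^2\|f_0\|_*^2/2)$, where $Z$ is a centered Gaussian of
variance $\|f_0\|_*^2$. Its $n$th derivative at $a=0$ is a polynomial in $Z$ with
bounded moments. Now apply H\"older's inequality, using
$|\psi+S\zeta|^2_D\le2|\psi|^2_D+2|S\zeta|^2_D$, Lemma~\ref{lem:reg} with $\phi=0$,
and $\E\sup_\square|S\zeta|^8\le C\log^4L$. The last bound follows from
\eqref{eq:cov3} and the Sobolev inequality
$\sup_\square|S\zeta|\le|\zeta(0)|+C|S\zeta|_\square$.
\end{proof}

In particular,
\begin{equation}\label{eq:coeff}
|\mathsf v^{(n)}|_r+|\mathsf b^{(n)}|_r+|\mathsf c^{(n)}|_r\le C(n)\log L\,\|K\|_r .
\end{equation}
As $h$ and its derivatives are bounded, we get
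$\|J(B)\|_\phi\le C_L\|K\|_r\,w(B,\phi)^r$. Note that $J$ is linear in $K$.

We now verify property \eqref{p:smooth}. A collection $\{X_i\}$ in \eqref{eq:R} is
determined by its union, which is a subset of at most $4L^2|Y|$ given blocks. So
the total weight of the terms in \eqref{eq:R}, after at most two differentiations
in $K$, is at most $\Theta^{|Y|}$, where $\Theta$ depends on $L$ but not on $M$.
We also have
\[
w(X_i,S(\phi+\zeta))\le w(Y,\phi)\big(1+\sup_{Y^+}|\zeta|\big),\qquad
\E\big(1+\sup_{Y^+}|\zeta|\big)^4\le CL^3|Y|,
\]
and we absorb the last factor into $\Theta^{|Y|}$.

Estimate each term by submultiplicativity, the Cauchy--Schwarz inequality and
Lemma~\ref{lem:reg}. This gives $G(Y,\phi)$, the required power of $w(Y,\phi)$, and
a product of factors. A polymer $X_i$ contributes $2^{|X_i|}M^{1-|X_i|}$ times the
norm of its activity. A block $B_l$ contributes $C_L\|K\|_0$ if it is not
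differentiated, and otherwise $C_L$ times the norms of the directions acting on it.

By \eqref{eq:geom}, $|Y|\le\#\{B_l\}+\sum_i(4+|X_i|/4)$. Distribute the factor
$(\Theta M)^{|Y|}$ accordingly, and take $M$ so large that
$2(\Theta M)^{1/4}\le M$. Every undifferentiated factor is then at most
$C_L\|K\|_0\le1$, and every differentiated one is at most $C_L$ times the norms of
its directions. This proves property \eqref{p:smooth}. The same bounds justify
differentiating \eqref{eq:R} in $\phi$ under the expectation.

\subsection{The contraction estimate}\label{sec:contr}
We verify property \eqref{p:contr}. Define $\Psi,\mathsf v,\mathsf b,\mathsf c,J$
from the activity $H$. A large polymer contributing to $\cL H(Y)$ has
$|X|\ge2|Y|$. By the preceding estimates, the large polymers contribute an
activity of norm at most
\begin{equation}\label{eq:large}
\sup_Y(4\Theta/M)^{|Y|}\|H\|_r\le L^{-1}\|H\|_r,
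\end{equation}
once $M$ is large. The rest of $\cL H$ lives on single blocks $B$ and equals
\begin{equation}\label{eq:small}
\sum_{x\in B\cap L^{-1}\Z^2}\Psi(\phi(x+\cdot/L))-J(B,\phi).
\end{equation}
Call a functional on $B$ \emph{negligible} if its $\|\cdot\|_\phi$ seminorm is at
most $CL^{-1}\log L\,\|H\|_r\,G(B,\phi)w(B,\phi)^r$. Let $t$ be one plus the
largest derivative of $\phi$ of order $1$, $2$ or $3$ on $B^+$. By the Sobolev
inequality, any fixed power of $t$ is at most $CG(B,\phi)^{1/2}$.

Fix $x$, and write $\phi(x+y/L)=a+u(y)$ with $a=\phi(x)$. We cut off $u$ just
outside $\square$. Then $\|u\|_{C^3}\le Ct/L$ and
$|u|_\square^2\le CL^{-2}|\phi|^2_{B^+}$. Let $\Psi_3(a,u)$ be the remainder in the
second-order Taylor expansion of $\Psi(a+u)$ in $u$. By Lemma~\ref{lem:shift}, for
$i,n\le3$,
\[
\|\partial_a^iD_u^n\Psi_3(a,u)\|\le
C\log L\,\|H\|_r\,w(B,\phi)^rG(B,\phi)^{1/2}(t/L)^{3-n}.
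\]
A unit variation of $\phi$ changes $a$ by at most $1$, and $u$ by at most $C/L$ in
$C^3$. Hence $L^2\Psi_3$ is negligible.

Next, $u$ differs from
$L^{-1}y\cdot\nabla\phi(x)+\frac12L^{-2}y\cdot\nabla^2\phi(x)y$ by at most
$CtL^{-3}$ in $C^3$, and the same holds for variations of $\phi$. The symmetry
$y\mapsto-y$ gives $D\Psi(a)[y_i]=0$. Up to $L^{-2}$ times a negligible
functional, the summand in \eqref{eq:small} is therefore
\[
\mathsf v(\phi(x))+L^{-2}\big(\mathsf c(\phi):\nabla^2\phi
+\tfrac12\nabla\phi\cdot\mathsf b(\phi)\nabla\phi\big)(x).
\]
Summing the second term over $x$ gives a Riemann sum of mesh $1/L$. By
\eqref{eq:coeff}, it differs negligibly from the integral over $B$. Moreover,
\[
\int_B\mathsf c(\phi):\nabla^2\phi
=\oint_{\partial B}\mathbf n_B\cdot\mathsf c(\phi)\nabla\phi
-\int_B\nabla\phi\cdot\mathsf c'(\phi)\nabla\phi .
\]
The boundary integral agrees with the one in $J$, together with its derivatives,
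unless $t\ge L$. Their difference is thus negligible.

Put $\tilde{\mathsf v}:=L^2(\mathsf v-\mathsf v(0))$ and
$\mathsf a:=\mathsf b-2\mathsf c'$. We have shown that $\cL H=H_1+H_2$, where
$\|H_2\|_r\le CL^{-1}\log L\,\|H\|_r$ and $H_1$ is the single-block activity
\[
H_1(B,\phi)=L^{-2}\sum_x\tilde{\mathsf v}(\phi(x))
+\frac12\int_B\nabla\phi\cdot\mathsf a(\phi)\nabla\phi .
\]
By \eqref{eq:linresp}, $\dot\Phi H_1=(\tilde{\mathsf v},\mathsf a)=:z$. The second
inequality of property \eqref{p:contr} now follows from \eqref{eq:coeff} and
\eqref{eq:linbound}. The same two estimates give
\[
|z|_r\le|\dot\Phi\cL H|_r+CL^{-1}\log L\,\|H\|_r,\qquad
|z^{(93)}|_r\le CL^2\log L\,\|H\|_r .
\]
Apply the standard interpolation inequality
\begin{equation}\label{eq:interp}
\max_{i\le3}|z^{(i)}|_r\le C\big(s^{-3}|z|_r+s^{90}|z^{(93)}|_r\big),\qquad0<s\le1,
\end{equation}
with $s=L^{-1/30}$. Since $\|H_1\|_r\le C\max_{i\le3}|z^{(i)}|_r$, we obtain
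\[
\|\cL H\|_r\le CL^{1/10}|\dot\Phi\cL H|_r+CL^{-9/10}\log L\,\|H\|_r .
\]
For large $L$ this is the first inequality of property \eqref{p:contr}.

\subsection{Observables}\label{sec:marks}
A \emph{mark} is a point $x$. Its block is the one containing it, with half-open
squares used to break ties. A \emph{marked activity} $O$ is a complex functional
on the polymers containing this block. It is local and consistent, but need not
have any symmetry. We write $\|O\|:=\|O\|_0$. The sum $Z[K;O]$ is defined like
$Z[K]$, except that exactly one polymer carries $O$ in place of $K$.

With two marks there are three marked activities $O^1,O^2,O^{12}$. The last lives
on polymers containing both marked blocks. In the corresponding sum, either two
different polymers carry $O^1$ and $O^2$, or one polymer carries $O^{12}$.

We extend \eqref{eq:R} to these sums, computing $J$ from $K$ alone. A mark at $x$
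moves to $x/L$. The only change is that a small marked polymer is assigned to the
union of the blocks of the marks it carries. Properties \eqref{p:id} and
\eqref{p:sym} persist, with the same $\mathcal E(K)$.

For a function $f$ on $\R$, let $[f]$ be the marked activity which equals
$f(\phi(x))$ on the block of the mark $x$ and vanishes on other polymers. Let
$\dot\sm O(a):=\sum_XO(X,a)$, summed over planar polymers.

\begin{lem}\label{lem:marks}
One step of the map has the form
\[
O^i\mapsto(\cP+\cN)O^i,\qquad
O^{12}\mapsto(\cP+\cN)O^{12}+(\cB+\cB')(O^1,O^2).
\]
The linear map $\cP$ and the bilinear map $\cB$ do not depend on $K$ and have norm
at most $C_L$. The maps $\cN$ and $\cB'$ have norm at most $C_L\|K\|_0$. In
addition:
\begin{enumerate}
\item[(a)] For one mark, or two marks in the same block, $\cP O=[f]+O'$, where
$\|O'\|\le CL^{-1}\|O\|$ and $|f^{(n)}|_0\le C(n)\|O\|$. If $O$ is periodic then so
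is $f$. Also $\cP[f]=[\E f(\cdot+\zeta(0))]$.
\item[(b)] For one mark, $|\dot\sm\cP O|_0\le C\|O\|$ and
$\|\cP O\|\le L^{-5/6}\|O\|+L^{1/6}|\dot\sm\cP O|_0$.
\item[(c)] If the marks are at sup-distance greater than $16$, then
$\|\cP O^{12}\|\le L^{-1}\|O^{12}\|$.
\end{enumerate}
Apart from (b), these estimates hold on each domain separately.
\end{lem}

\begin{proof}
Let $\cP$ and $\cB$ collect the terms without unmarked factors. The norm bounds
follow from the proof of property \eqref{p:smooth}, with the marked factors in the
role of the differentiated ones. In (c) only large polymers occur, and
\eqref{eq:large} applies.

For (a), let $\Psi(\psi)$ be the sum of $\E O(X,\psi+S\zeta)$ over small $X$, and
put $f(a):=\Psi(a)$. Lemma~\ref{lem:shift} holds for this $\Psi$, with $r=0$ and
$\square$ centered at the marked block. Expand as in Section~\ref{sec:contr} around
the first mark, but only to order zero in $u$. The remainder has norm at most
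$CL^{-1}\|O\|$, as does the contribution of large polymers. The formula for
$\cP[f]$ is immediate. Finally, (b) follows from (a) and \eqref{eq:interp}, because
$\dot\sm[f]=f$ and $|\dot\sm O'|_0\le C\|O'\|$.
\end{proof}

\section{Rotational symmetry and the response}\label{sec:ward}

\subsection{The response of an activity}
Let $\chi_k(x):=e^{ik\cdot x}$.

\begin{lem}\label{lem:cluster}
There is $c>0$ such that for $\|K\|_0\le c$ there are continuous functions
$f_K(a)$, $\Sigma_K(a,k)$, $\sA_K(a)$ and $\sm_{K,O}(a)$ with the following
properties. Along any sequence of tori whose girth tends to infinity and on which
$\chi_k$ is defined,
\[
\frac{\log Z[K](a)}{|\Lambda|}\to f_K(a),\quad
\frac{D^2\log Z[K](a)[\chi_k,\chi_{-k}]}{|\Lambda|}\to\Sigma_K(a,k),\quad
\frac{Z[K;O](a)}{Z[K](a)}\to\sm_{K,O}(a).
\]
The convergence is uniform in $K$, and so is the expansion
\begin{equation}\label{eq:Sigma}
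\Sigma_K(a,k)=\Sigma_K(a,0)+k\cdot\sA_K(a)k+O(|k|^3),\qquad k\to0,
\end{equation}
in which $\sA_K(a)$ is symmetric. The \emph{response}
$\Phi(K):=(f_K-f_K(0),\sA_K)$ satisfies $\Phi(0)=0$, $D\Phi(0)=\dot\Phi$ and
\[
|D\Phi(K)H|_r\le C\|H\|_r,\qquad|D^2\Phi(K)[H,H']|_{r+r'}\le C\|H\|_r\|H'\|_{r'}.
\]
Finally, $|\sm_{K,O}-\dot\sm O|_0\le C\|K\|_0\|O\|$.
\end{lem}

\begin{proof}
We use the cluster expansion in the following form \cite{KP,Ueltschi}. Suppose
that $\bar z\ge0$ satisfies
$\sum_{X'\cap X\ne\emptyset}\bar z(X')e^{2|X'|}\le|X|$ for all $X$. Then for
weights $|z|\le\bar z$, the logarithm of the partition function of disjoint
polymers equals $\sum_{\mathcal X}\varphi(\mathcal X)\prod_iz(X_i)$. Here
$\mathcal X=(X_1,\dots,X_n)$ runs over tuples with connected union, the coefficient
$\varphi(\mathcal X)$ depends only on their intersection graph and equals $1$ for
$n=1$, and for every block $B$,
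\begin{equation}\label{eq:KP}
\sum_{\mathcal X\text{ meeting }B}|\varphi(\mathcal X)|\prod_i\bar z(X_i)e^{|X_i|}\le C.
\end{equation}
The hypothesis holds for $\bar z(X)=2cM^{1-|X|}$, with $c$ small and $M$ large.

At a constant field $G=1$, so $\|K(X)\|_a\le\|K\|_rM^{1-|X|}(1+|a|)^r$. We may
therefore differentiate the expansion term by term, in the field and in $K$. Put
$K^{\mathcal X}:=\varphi(\mathcal X)\prod_iK(X_i)$. Define $f_K$ and $\sA_K$ by
\eqref{eq:linresp}, with polymers replaced by tuples and $H(X)$ by $K^{\mathcal X}$.
Similarly, let $\Sigma_K(a,k):=\sum^*D^2K^{\mathcal X}(a)[\chi_k,\chi_{-k}]$.

Tuples on a torus with $\sum|X_i|$ less than half the girth correspond to planar
ones. By \eqref{eq:KP}, the others contribute an exponentially small amount per
block. This proves the convergence. Taylor expansion of $\chi_{\pm k}$ gives
\eqref{eq:Sigma}. Both this expansion and differentiation in $K$ cost only powers
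of $\sum|X_i|$, which \eqref{eq:KP} absorbs. The statements about $O$ follow in the
same way, since $Z[K;O]/Z[K]$ is the derivative of $\log Z[K+tO]$ at $t=0$.
\end{proof}

We decrease $\eps_L$ so that the lemma applies to $K$ and to $\cR K$ whenever
$\|K\|_0\le\eps_L$. By the chain rule, $\Phi\circ\cR$ then satisfies the bounds of
property \eqref{p:smooth}. Replacing $\phi$ by $-\phi$ in $K$ replaces $a$ by $-a$
in $\Phi(K)$.

\subsection{Ward identities}
For a family $V(B,\phi)$ of block functionals let
\[
\cK[V](X):=\prod_{B\subset X}\big(e^{V(B)}-1\big),\qquad\text{so that}\qquad
Z[\cK[V]]=e^{\sum_BV(B)}.
\]
Our model corresponds to $K_0:=\cK[U]$ and $K_{j+1}:=\cR_jK_j$. The sequence is
defined as long as it stays in the domain of the map.

Let $F$ be a local observable. Choose a mark and a square polymer $X_F$ containing
the marked block and the points on which $F$ depends. Define
\begin{equation}\label{eq:O0}
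O_0(X):=\mathbf 1_{X\supset X_F}\,F\,e^{U(X_F)}
\prod_{B\subset X,\ B\not\subset X_F}\big(e^{U(B)}-1\big).
\end{equation}
Then $Z[K_0;O_0]=Fe^U$. Let $O_j$ be the iterates of $O_0$, and put
$\sm_j(F,a):=\sm_{K_j,O_j}(a)$. For a symmetric matrix $A$ write
$A^g(a):=R_{ga}AR_{-ga}$.

\begin{lem}\label{lem:ward}
Suppose that $K_j$ is defined, and let $A_j:=\sA_{K_j}(0)$. Then
\[
\Phi(K_j)=(0,A_j^g).
\]
Moreover, $\sm_j(\tau_xF,a)=\sm_j(F,a)$ for all $x$, and
$\sm_j(F^\alpha,a)=\sm_j(F,a+\alpha/g)$ whenever $R_\alpha$ has rational entries.
\end{lem}

\begin{proof}
By property \eqref{p:id} there is a number $\mathcal E_j$ such that, on every torus,
\begin{equation}\label{eq:Zj}
\begin{aligned}
Z[K_j](\phi)&=e^{-\mathcal E_j|\Lambda|}\,\E\big[e^U(S^j\phi+\xi_j)\big],\\
Z[K_j;O_j](\phi)&=e^{-\mathcal E_j|\Lambda|}\,\E\big[(Fe^U)(S^j\phi+\xi_j)\big].
\end{aligned}
\end{equation}
The expectations make no reference to blocks, and the covariance of $\xi_j$ is the
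periodization of a radial function. Translation invariance follows at once.

Let $R_\alpha$ have rational entries and let $k\in2\pi\mathbb Q^2$. For large and
suitably divisible $\ell$, both $\Lambda=\R^2/\ell\Z^2$ and
$\Lambda'=\R^2/\ell R_\alpha\Z^2$ are domains, and $\chi_k$ is defined on
$\Lambda$. By \eqref{eq:sym} and \eqref{eq:Zj}, the value of $Z[K_j]$ at a field
$\phi$ on $\Lambda$ equals its value at $\phi\circ R_{-\alpha}+\alpha/g$ on
$\Lambda'$. Letting $\ell\to\infty$ gives
\[
f_{K_j}(a+\alpha/g)=f_{K_j}(a),\qquad
\Sigma_{K_j}(a+\alpha/g,R_\alpha k)=\Sigma_{K_j}(a,k),
\]
and likewise the identity for $\sm_j$. Such $\alpha$ and $k$ are dense, so the two
displayed identities hold for all $\alpha$ and $k$ by continuity. Now take $a=0$
and use \eqref{eq:Sigma}.
\end{proof}

\section{Decay of the effective interaction}\label{sec:flow}

\begin{thm}\label{thm:flow}
There is $\eps_0>0$, depending only on $P$, such that for $\eps\le\eps_0$ and
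$0<T\le1$ one can choose $\sigma$, with $|\sigma|\le C_L\eps$, for which $K_j$ is
defined for all $j$ and
\[
\|K_j\|_0\le C_L\eps\,(1-T/4)^j .
\]
\end{thm}

\subsection{Tools}
Let $H^\ev(X,\phi):=\frac12(H(X,\phi)+H(X,-\phi))$ and
\[
\tn H:=\max\big(\|H\|_0,\ g^{-1}\|H\|_1,\ g^{-2}\|H^\ev\|_2\big).
\]
For functions of $a$ we define $\tn\cdot$ in the same way, using $|\cdot|_r$. Then
$\tn H\le g^{-2}\|H\|_0$ and $|u(0)|\le g^2\tn u$. The functions $\sin2ga$ and
$\cos2ga-1$ and their first three derivatives have norm at most $C$. Hence, with
$A^\circ$ the traceless part of $A$,
\begin{equation}\label{eq:Ag}
\max_{i\le3}\tn{(A^g-A)^{(i)}}\le C|A^\circ| .
\end{equation}
The matrix $\dot\sA_{\cL H}(0)$ depends only on $H^\ev$. Properties \eqref{p:sym}
and \eqref{p:contr} therefore give
\begin{equation}\label{eq:tcontr}
\tn{\cL H}\le L^{-5/6}\tn H+L^{1/6}\tn{\dot\Phi\cL H},\qquad
|\dot\sA_{\cL H}(0)|\le Cg^2\log L\,\tn H .
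\end{equation}

\begin{lem}\label{lem:nonlin}
Let $K=K^\ev$, and let $K$ and $K+H$ lie in the domain of $\cR$. Then
\[
\tn{\cR(K+H)-\cR K-\cL H}\le C_L\big(\|K\|_0+\tn H\big)\tn H .
\]
The same holds with $\Phi\circ\cR$ and $\dot\Phi\cL$ in place of $\cR$ and $\cL$.
\end{lem}

\begin{proof}
The expression equals
\[
(D\cR(K)-\cL)H+\int_0^1(1-t)\,D^2\cR(K+tH)[H,H]\,dt .
\]
The operator $D\cR(K)-\cL$ has norm at most $C_L\|K\|_0$ for each $\|\cdot\|_r$.
As $K$ is even, it commutes with taking even parts. For $r=0,1,2$, the integral
has norm at most $C_L$ times $\|H\|_0^2$, $\|H\|_0\|H\|_1$ and $\|H\|_1^2$
respectively. Each of these is at most $g^r\tn H^2$. The proof for
$\Phi\circ\cR$ is identical.
\end{proof}

The map $\cK$ obeys similar bounds. Suppose that $|V(B,\phi)|\le\eta|\phi|_B^2$ and
$\|V(B)\|_\phi\le\eta(1+|\phi|_B)^4$, with $\eta$ small. Then
\begin{equation}\label{eq:block}
\|e^{V(B)}-1\|_\phi\le e^{|V(B,\phi)|}\|V(B)\|_\phi(1+\|V(B)\|_\phi)^3
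\le C\eta\,e^{\lambda|\phi|_B^2/4}.
\end{equation}
Measure a direction $u$ by the supremum of
$\|u(B)\|_\phi(1+|\phi|_B)^{-4}w(B,\phi)^{-r}$. If $C\eta M\le\frac12$, the product
rule and \eqref{eq:block} show that the first two derivatives of $\cK$ at $V$
satisfy the bounds of property \eqref{p:smooth}. Also, $D\cK(0)u$ is the
single-block activity $u$.

\subsection{Comparison sequences}
Let $\omega_j:=e^{-2g^2\Gamma_j(0)}$. Let $\Omega_j$ act on symmetric matrices by
multiplying the traceless part by $\omega_j$ and preserving the trace. By
\eqref{eq:cov3} and $\pi(1+\sigma)\ge3$,
\begin{equation}\label{eq:omega}
cL^{-1/3}\le\omega_j\le1-g^2/2,\qquad\omega_j^{-1}-1\le C_Lg^2 .
\end{equation}
We define activities $Q_j^g[A]$ and $Q_j^0[A]$, linear in $A$. At $j=0$ they live on
single blocks:
\[
Q_0^g[A](B):=\frac12\int_B\nabla\phi\cdot A^g(\phi)\nabla\phi,\qquad
Q_0^0[A](B):=\frac12\int_B\nabla\phi\cdot A\nabla\phi .
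\]
At later scales, $Q^g_{j+1}[A]:=\cL Q_j^g[\Omega_j^{-1}A]$ and
$Q_{j+1}^0[A]:=\cL Q_j^0[A]$. Put $\Delta_j[A]:=Q_j^g[A]-Q_j^0[A]$.

\begin{lem}\label{lem:Q}
For all $j$ we have $\dot\Phi Q_j^g[A]=(0,A^g)$, $\dot\Phi Q_j^0[A]=(0,A)$ and
\[
\|Q_j^g[A]\|_0,\ \|Q_j^0[A]\|_0\le2L^{1/6}|A|,\qquad
\tn{\Delta_j[A]}\le C_L|A^\circ| .
\]
\end{lem}

\begin{proof}
Differentiating property \eqref{p:id} at $K=0$ shows that $\sum_Y\cL H(Y,\phi)$ and
$\E\sum_XH(X,S(\phi+\zeta))$ differ by a constant. The vector $\nabla\zeta(x)$ is
isotropic and independent of $\zeta(x)$, and $A^g$ has constant trace. Thus
\[
\E\int\nabla(\phi+\zeta)\cdot A^g(\phi+\zeta)\nabla(\phi+\zeta)
=\int\nabla\phi\cdot(\Omega_jA)^g(\phi)\nabla\phi+\text{const}.
\]
These integrals are invariant under $S$. By induction, on every torus
$\sum_XQ_j^g[A](X)$ equals $\frac12\int\nabla\phi\cdot A^g(\phi)\nabla\phi$ up to a
constant. This determines the linear response, as in Lemma~\ref{lem:cluster}. The
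case of $Q_j^0$ is the same.

The bounds hold at $j=0$, the last one by \eqref{eq:Ag}. The first two propagate
by property \eqref{p:contr}, since $L^{-5/6}\omega_j^{-1}\le\frac12$. For the last,
note that $\Delta_j$ vanishes on multiples of the identity. For traceless $A$,
\[
\Delta_{j+1}[A]=\omega_j^{-1}\cL\Delta_j[A]+(\omega_j^{-1}-1)Q^0_{j+1}[A].
\]
The first term has linear response $(0,A^g-\omega_j^{-1}A)$. Hence \eqref{eq:Ag},
\eqref{eq:tcontr} and \eqref{eq:omega} give
$\tn{\Delta_{j+1}[A]}\le\frac12\tn{\Delta_j[A]}+C_L|A|$.
\end{proof}

The Gaussian model with constant matrix $A$ corresponds to the even activities
$K_0^A:=\cK[Q_0^0[A]]$ and $K^A_{j+1}:=\cR K_j^A$.

\begin{lem}\label{lem:gauss}
If $|A|$ and $|A'|$ are small enough in terms of $L$, then for all $j$ the activity
$K_j^A$ is defined, $\Phi(K_j^A)=(0,A)$, $\|K_j^A\|_0\le3L^{1/6}|A|$ and
\[
\|K_j^A-K_j^{A'}-Q_j^0[A-A']\|_0\le C_L(|A|+|A'|)|A-A'| .
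\]
\end{lem}

\begin{proof}
Whenever $K_j^A$ is defined, the analog of \eqref{eq:Zj} is a Gaussian integral. It
does not depend on a constant background, and
\[
\Sigma_{K_j^A}(a,k)=\frac{k\cdot Ak}{1-\hat\Xi(k)\,k\cdot Ak},
\]
where $\hat\Xi$ is the spectral density of $S^{-j}\xi_j$. Since $\hat\Xi$ is
bounded, $\Phi(K_j^A)=(0,A)$.

Let $H_j:=K_j^A-K_j^{A'}-Q_j^0[A-A']$ and $\eta:=|A|+|A'|$. The bounds on $\cK$
give $\|H_0\|_0\le C_L\eta|A-A'|$. Suppose that the lemma holds at step $j$. By
property \eqref{p:smooth},
\[
\|H_{j+1}-\cL H_j\|_0\le C_L\eta\,(\|H_j\|_0+|A-A'|).
\]
The same bound holds for $|\dot\Phi\cL H_j|_0$. Indeed, it applies to the nonlinear
part of $\Phi\circ\cR$, and
\[
\Phi(K_{j+1}^A)-\Phi(K_{j+1}^{A'})=(0,A-A')=\dot\Phi\cL Q_j^0[A-A'].
\]
For small $\eta$, property \eqref{p:contr} yields
$\|H_{j+1}\|_0\le\frac12\|H_j\|_0+C_L\eta|A-A'|$. This propagates the bound on
$H_j$. Its case $A'=0$, together with Lemma~\ref{lem:Q}, gives the bound on $K_j^A$
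at each step.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:flow}}
Let $\eta\le\sigma_0$ be small in terms of $L$, and suppose first that
$|\sigma|,\eps\le\eta$. Recall that $A_j=\sA_{K_j}(0)$. Write
\[
K_j=K_j^{A_j}+\Delta_j[A_j]+V_j,\qquad
u_j:=\max\big(|A_j^\circ|,\,L\tn{V_j}\big),\qquad
\alpha_j:=A_{j+1}-\Omega_jA_j .
\]

\emph{The initial step.} Since $\log Z[K_0]=U$, we have $A_0=\sigma I-D^2W(0)$. Let
$W_4$ be the difference between $W$ and its quadratic part. As $W$ is even,
$\|D^iW_4(\xi)\|\le C\eps|\xi|^{4-i}$ for $i\le4$. We have
\[
U(B)-Q_0^0[A_0](B)=\Delta_0[A_0](B)-g^{-2}\int_BW_4(gR_{-g\phi}\nabla\phi).
\]
The first term on the right is controlled by \eqref{eq:Ag}, with
$|A_0^\circ|\le C\eps$. The second has seminorm at most $C\eps g^2(1+|\phi|_B)^4$.
The proof of Lemma~\ref{lem:nonlin}, applied to $\cK$, gives
$\tn{K_0-K_0^{A_0}}\le C_L\eps$. Hence $u_0\le C_L\eps$.

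\emph{The inductive step.} We prove that
\begin{equation}\label{eq:ind}
|\alpha_j|\le g^2u_j/4,\qquad u_{j+1}\le(1-g^2/4)u_j .
\end{equation}
Assume this at all earlier steps. Then $\sum_{i<j}|\alpha_i|\le u_0$. Since
$\Omega_i$ preserves the trace,
\begin{equation}\label{eq:Aj}
|A_j-\sigma I|\le C_L\eps .
\end{equation}
So $\|K_j\|_0\le C_L\eta$. Consequently $K_{j+1}$ is defined and
$|A_{j+1}|\le C_L\eta$.

Apply Lemma~\ref{lem:nonlin} with $K=K_j^{A_j}$ and $H=\Delta_j[A_j]+V_j$. Since
$\cL\Delta_j[A_j]=Q^g_{j+1}[\Omega_jA_j]-Q^0_{j+1}[A_j]$, it gives
\begin{align}
K_{j+1}&=K_{j+1}^{A_j}+Q_{j+1}^g[\Omega_jA_j]-Q^0_{j+1}[A_j]+\cL V_j+N_j,
\label{eq:step1}\\
\Phi(K_{j+1})&=\big(0,(\Omega_jA_j)^g\big)+\dot\Phi\cL V_j+n_j,\label{eq:step2}
\end{align}
with $\tn{N_j},\tn{n_j}\le C_L\eta u_j$. In \eqref{eq:step2} we used the responses
computed in Lemmas~\ref{lem:Q} and~\ref{lem:gauss}. By Lemma~\ref{lem:ward}, the
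left-hand side of \eqref{eq:step2} is $(0,A_{j+1}^g)$. Thus
\begin{equation}\label{eq:key}
\dot\Phi\cL V_j=(0,\alpha_j^g)-n_j .
\end{equation}
Evaluating at $a=0$ and using \eqref{eq:tcontr}, we obtain
\begin{equation}\label{eq:alpha}
g^{-2}|\alpha_j|\le C\log L\,\tn{V_j}+C_L\eta u_j\le u_j/4 .
\end{equation}
Together with \eqref{eq:omega}, this gives $|A_{j+1}^\circ|\le(1-g^2/4)u_j$ and
$|A_{j+1}-A_j|\le C_Lg^2u_j$.

It remains to bound $V_{j+1}$. By \eqref{eq:step1},
\[
V_{j+1}=\cL\big(V_j-Q_j^g[\Omega_j^{-1}\alpha_j]\big)+N_j
-\big(K_{j+1}^{A_{j+1}}-K_{j+1}^{A_j}-Q^0_{j+1}[A_{j+1}-A_j]\big).
\]
By Lemma~\ref{lem:gauss}, the last bracket has $\tn\cdot$-norm at most
$C_L\eta g^{-2}|A_{j+1}-A_j|\le C_L\eta u_j$. By \eqref{eq:key}, the first term has
linear response $-n_j$. Also
$\tn{Q_j^g[\Omega_j^{-1}\alpha_j]}\le CL^{1/2}g^{-2}|\alpha_j|$, by
Lemma~\ref{lem:Q} and \eqref{eq:omega}. Now \eqref{eq:tcontr} and \eqref{eq:alpha}
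give
\[
\tn{V_{j+1}}\le CL^{-1/3}\log L\,\tn{V_j}+C_L\eta u_j\le\frac{u_j}{2L}.
\]
This proves \eqref{eq:ind}. No condition on $\eta$ has involved $g$.

\emph{The choice of $\sigma$.} By \eqref{eq:ind}, $A_j$ converges to a matrix
$s(\sigma)I$, and
\begin{equation}\label{eq:limit}
|A_j-s(\sigma)I|\le C_L\eps(1-g^2/4)^j,\qquad|\sigma|\le\eta .
\end{equation}
Each $A_j$ is continuous in $\sigma$. To see this, fix a torus and realize $\xi_j$
as a Fourier series with standard Gaussian coefficients not depending on $\sigma$.
By \eqref{eq:Zj} and dominated convergence, $D^2\log Z[K_j](0)[\chi_k,\chi_{-k}]$
is continuous in $\sigma$. The matrix $A_j$ is obtained from these quantities by
the two limits in Lemma~\ref{lem:cluster}, both of which are uniform.

Thus $s$ is continuous, and $|s(\sigma)-\sigma|\le C_L\eps$ by \eqref{eq:Aj}. Choose
$\eps_0\le\eta$ with $C_L\eps_0<\eta$. Then $s$ has a zero $\sigma$ with
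$|\sigma|\le C_L\eps$. For this $\sigma$, the theorem follows from \eqref{eq:ind},
\eqref{eq:limit} and the bound $\|K_j\|_0\le C_L(|A_j|+u_j)$.\qed

\section{Proof of main theorem}\label{sec:proof}

Fix $\sigma$ as in Theorem~\ref{thm:flow}. Put $\kappa:=1+\sigma$ and
$\eps_j^*:=\eps(1-T/4)^j$. In this section $\vartheta\in[\frac34,1)$ depends on $T$
and may increase from line to line. Constants $C'$ may depend on $L$, on $T$ and on
the observables, but not on $x$, $j$ or $N$.

The torus of side $L$ has finitely many polymers, and
$\E G(\Lambda,\psi_N)^2\le C_L$ if $\lambda$ is small. By \eqref{eq:split},
\eqref{eq:Zj} and Theorem~\ref{thm:flow}, for large $N$,
\begin{equation}\label{eq:last}
\av F_{L^N}=\frac{\E Z[K_{N-1};O_{N-1}](\psi_N)}{\E Z[K_{N-1}](\psi_N)}
=\E\sum_XO_{N-1}(X,\psi_N)+O\big(C_L\eps^*_{N-1}\|O_{N-1}\|\big).
\end{equation}

For a product of two observables with marks at $0$ and $x$, define $O^1_0$ and
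$O^2_0$ by \eqref{eq:O0}. Define $O_0^{12}$ by the same formula, using the product
of the observables and the union of their squares. These activities have norm at
most $C'$. Let $n$ be the first scale at which $x/L^n$ belongs to the block at the
origin, so that $L^n\asymp1+|x|$. We always take $N$ large after fixing $x$, and we
consider $O_j^{12}$ only on the torus of side $L^{N-j}$. Lemma~\ref{lem:marks}(c)
applies for $j\le n-2$. For $j\ge n$ the marks share a block, so the bilinear terms
vanish, and \eqref{eq:last} holds for the product with $O^{12}$ in place of $O$.

\begin{lem}\label{lem:prop}
Suppose that at scale $i$ there is one mark, or two marks in the same block, and
that $O_i$ is periodic. Let $\hat O_j$ evolve from a periodic $\hat O_i$ by $\cP$
alone. There is a number $z$ such that for all $j\ge i$,
\begin{gather*}
\|O_j\|\le C'\|O_i\|,\qquad\|O_j-[z]\|\le C'\vartheta^{j-i}\|O_i\|,\\
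\|O_j-\hat O_j\|\le C'\big(\|O_i-\hat O_i\|+\vartheta^i\|O_i\|\big).
\end{gather*}
\end{lem}

\begin{proof}
Let $\cP_{i,j}$ be the product of the maps $\cP$ from scale $i$ to scale $j$. Apply
Lemma~\ref{lem:marks}(a) repeatedly to the remainder $O'$. This writes
$\cP_{i,j}O$ as a remainder of norm at most $2^{-(j-i)}\|O\|$ plus terms indexed by
$1\le l\le j-i$. The $l$th term comes from a periodic function of $C^3$-norm at
most $C2^{-l}\|O\|$, convolved with a Gaussian of variance at least $j-i-l$. On the
circle $\R/(2\pi/g)\Z$, such convolutions converge exponentially fast to the mean.
Hence $\cP_{i,j}O$ is within $C'\vartheta^{j-i}\|O\|$ of a constant activity which
does not depend on $j$ and has norm at most $C\|O\|$. All three claims follow from
\[
O_j=\cP_{i,j}O_i+\sum_{i\le l<j}\cP_{l+1,j}\,\cN_lO_l,\qquad
\|\cN_l\|\le C_L\eps^*_l,
\]
and the discrete Gronwall inequality.
\end{proof}

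\subsection{Invariance and mixing}
Apply Lemma~\ref{lem:prop} to \eqref{eq:O0}. By \eqref{eq:last}, the limit $\av F$
exists and equals $z$, and $|\av F|\le C'\|O_0\|$. Translation invariance is
inherited from the torus.

By Lemma~\ref{lem:cluster}, $\sm_j(F,a)\to\av F$ for every $a$. So
Lemma~\ref{lem:ward} gives $\av{F^\alpha}=\av F$ for a dense set of $\alpha$. If one
square is used for all $F^\alpha$, the activity \eqref{eq:O0} is norm-continuous in
$\alpha$, by \eqref{eq:block} and the Sobolev inequality. The identity therefore
holds for all $\alpha$.

To prove mixing, we may subtract constants and assume that $\av F=\av{F'}=0$. Then
$\|O_j^1\|,\|O_j^2\|\le C'\vartheta^j$ by Lemma~\ref{lem:prop}. For $j\le n-2$,
Lemma~\ref{lem:marks} gives
\[
\|O_{j+1}^{12}\|\le(L^{-1}+C_L\eps^*_j)\|O_j^{12}\|+C'\vartheta^{2j}.
\]
The step from $n-1$ to $n$ costs a bounded factor, so
$\|O_n^{12}\|\le C'\vartheta^{2n}$. Lemma~\ref{lem:prop} and \eqref{eq:last} now
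yield $|\av{F\,\tau_xF'}|\le C'\vartheta^{2n}$. This proves part (1).

\subsection{The power law}
Let $F=e^{ip\theta(x)}$, with the mark at $x$ and with $X_F$ its block. Put
$e(a):=e^{ipga}$. By Lemma~\ref{lem:ward} and continuity in $a$,
$\sm_j(F,a)=m_je(a)$, where $m_j$ does not depend on $x$ and $m_0=1$. We have
$\cP[e]=\mu_j[e]$, where
\[
\mu_j:=e^{-p^2T\Gamma_j(0)/2}\ge cL^{-1/3}
\]
because $p^2T\le4$. Write $O_j=m_j[e]+H_j$ and $z_j:=m_{j+1}-\mu_jm_j$. Note that
$\|H_0\|\le C_L\eps$.

Lemmas~\ref{lem:marks} and~\ref{lem:cluster} give
\[
|\dot\sm\cP H_j-z_je|_0\le C_L\eps^*_j\|O_j\|,\qquad
H_{j+1}=\cP\big(H_j-z_j\mu_j^{-1}[e]\big)+\cN O_j .
\]
The two bounds of Lemma~\ref{lem:marks}(b) then show that
\[
|z_j|\le C\|H_j\|+C_L\eps^*_j\|O_j\|,\qquad
\|H_{j+1}\|\le CL^{-1/2}\|H_j\|+C_L\eps^*_j\|O_j\| .
\]
Let $t_j:=\|H_j\|/|m_j|$. As long as $t_j$ is small in terms of $L$, these
inequalities give
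\[
\Big|\frac{m_{j+1}}{\mu_jm_j}-1\Big|\le C_L(t_j+\eps^*_j)\le\frac12,\qquad
t_{j+1}\le CL^{-1/6}t_j+C_L\eps^*_j .
\]
After decreasing $\eps_0$, independently of $T$, induction gives
$t_j\le C_L\eps_j^*$ for all $j$. Put $\hat m_j:=\prod_{i<j}\mu_i$. Then
$m_j/\hat m_j$ converges to some $b\ne0$, and
\begin{equation}\label{eq:onept}
\|O_j-b\,\hat m_j[e]\|\le C'\vartheta^j\hat m_j .
\end{equation}

Now take the two observables $e^{ip\theta(0)}$ and $e^{-ip\theta(x)}$. Let
$\hat O_j^1,\hat O_j^2,\hat O_j^{12}$ be their marked activities when $U$ is
replaced by $0$, so that $\hat O^1_j=\hat m_j[e]$ and
$\hat O^2_j=\hat m_j[\bar e]$. Since $L^{-1}+C_L\eps\le\mu_j^2/2$,
Lemma~\ref{lem:marks} gives $\|O_j^{12}\|,\|\hat O_j^{12}\|\le C'\hat m_j^2$ for
$j\le n$. Let $d_j:=\|O_j^{12}-|b|^2\hat O_j^{12}\|$. By the same lemma and
\eqref{eq:onept},
\[
d_{j+1}\le L^{-1}d_j+C'\vartheta^j\hat m_j^2,\qquad j\le n-2,
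\]
and this holds for $j=n-1$ with $C_L$ in place of $L^{-1}$. Thus
$d_n\le C'\vartheta^n\hat m_n^2$. By Lemma~\ref{lem:prop}, the same bound holds for
all $d_j$ with $j\ge n$. Letting $N\to\infty$ in \eqref{eq:last}, we obtain
\[
\av{e^{ip(\theta(0)-\theta(x))}}
=|b|^2\exp\Big(-p^2T\int(1-\cos k\cdot x)\,\hat C(k)\frac{dk}{(2\pi)^2}\Big)
+O\big(C'\vartheta^n\hat m_n^2\big).
\]
The integral equals $(2\pi\kappa)^{-1}\log|x|+\text{const}+o(1)$. By
\eqref{eq:cov3}, $\hat m_n^2\le C'|x|^{-p^2T/(2\pi\kappa)}$. This proves part (2).

\subsection{The scaling limit}
Let $Y_N:=g\int\phi(L^Nx)f(x)\,dx$. Tilting $\E_\sigma$ by $e^{Y_N}$ shifts $\phi$
by its covariance with $Y_N$. This shift has the form $S^{N-1}v_N$, where $v_N$ is
bounded in $H^5$ on the torus of side $L$, because $f$ is smooth. Hence
\[
\av{e^{Y_N}}_{L^N}=\E_\sigma[e^{Y_N}]\;
\frac{\E Z[K_{N-1}](\psi_N+v_N)}{\E Z[K_{N-1}](\psi_N)} .
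\]
The ratio tends to $1$ by Theorem~\ref{thm:flow}. The first factor tends to the
stated limit, since $|k|^2\hat C(k)\to1/\kappa$ as $k\to0$. This proves part (3) and
completes the proof of Theorem~\ref{thm:main}.\qed

\section{Discussion and open questions}\label{sec:open}

We have shown that a small difference between the Frank constants does not produce
long-range order at any low temperature, and that it disappears at large
distances. Several related problems remain.

{\bf Large anisotropy}. The prediction of \cite{NP} is expected to hold for every
$|\delta|<1$ at sufficiently low temperature. Lemma~\ref{lem:ward} reflects only
symmetry, but our expansion needs the Gaussian activities $K_j^A$ to be small.
Removing this restriction seems to require fluctuation covariances which depend on
the background angle.

{\bf Disclinations}. Our angle is real-valued. One expects Theorem~\ref{thm:main}(2)
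to survive the addition of disclinations of small activity when $T<\pi\kappa/8$. To
use our method, one would need a way of integrating them out scale by scale which
respects \eqref{eq:sym} exactly.

{\bf Hard needles}. Is every Gibbs measure of hard needles in the plane invariant
under rotations? A proof must distinguish this system from a crystal, for which the
answer should be negative. In our setting the distinction comes from the
contraction estimate, and we know of no substitute for it without a small
parameter.

{\bf Smectics}. The Landau--Peierls argument against long-range layering in three
dimensions also rests on a stiffness which vanishes because of rotational symmetry.
It would be interesting to see whether identities like those of
Section~\ref{sec:ward} lead to a proof for a rotation-invariant model.

\end{document}
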